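\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathscr O}\newcommand{\cH}{\mathscr H}
\newcommand{\cS}{\mathscr S}\newcommand{\cF}{\mathscr F}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hg}{Hg}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Pic}{Pic}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{kob}[thm]{Key observation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Hodge classes on powers of surfaces with $p_g=q=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
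\maketitle

\section{Introduction}
\subsection{Background and motivation}
Let $T\subset H^2(X)$ be a Hodge structure of $K3$ type in the cohomology of a smooth projective variety. The Kuga--Satake construction embeds $T$ in the cohomology of an abelian variety, and the Hodge conjecture predicts that the embedding is algebraic. When it is, questions about Hodge classes in the tensor powers of $T$ become questions about abelian varieties.

For hyperk\"ahler varieties of Kummer type this plan has been carried out. O'Grady~\cite{OG} showed that the Kuga--Satake variety is isogenous to a power of the intermediate Jacobian, and that the latter is of Weil type. Markman~\cite{Ma} proved that its Weil classes are algebraic, and Voisin~\cite{Vo} obtained the Kuga--Satake cycle from their work. For the Hodge conjecture on the varieties themselves see~\cite{FF,WW}.

Much less is known for surfaces. By Zarhin~\cite{Za}, the Hodge tensors of an irreducible $T$ are generated by its endomorphisms and by certain determinants. On a $K3$ surface the endomorphisms are algebraic if they form a CM field, by Buskin's theorem~\cite{Bu}. Real multiplication and the determinants have been treated only in special families, for instance by Varesco~\cite{Va}, who uses a Kuga--Satake cycle. These arguments depend on twistor deformations or on an explicit description of the family.

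Surfaces with $p_g=q=2$ and surjective Albanese map also carry a Hodge structure of $K3$ type. They have no twistor deformations, and they have not been classified. Commelin and Penegini~\cite{CP} proved the Tate and Mumford--Tate conjectures for a number of the known families, starting from quotients of products of curves.

In this paper we prove that on \emph{every} such surface all Hodge tensors of this Hodge structure are algebraic. The proof uses no classification, no deformation, and no Kuga--Satake cycle.

\subsection{Main results}
Let $S$ be a smooth projective surface with $p_g=q=2$, and assume that its Albanese map $a\colon S\to A$ is surjective. Write
\begin{equation*}
H^2(S)=a^{*}H^2(A)\oplus H,\qquad H:=\ker(a_{*}).
\end{equation*}
Then $h^{2,0}(H)=1$. We let $T\subset H$ be the irreducible summand with $T^{2,0}\neq 0$, and we let $T(A)\subset H^2(A)$ be the transcendental part.

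The only Hodge types that occur in $\bigwedge^k H\subset H^{2k}(S^k)$ are $(k+1,k-1)$, $(k,k)$ and $(k-1,k+1)$. Grothendieck's generalized Hodge conjecture therefore predicts that $\bigwedge^k H$ comes from a surface. Our first result confirms this.

\begin{thm}\label{thm:first}
For every $k\ge 1$ there exist a smooth projective surface $Y_k$, possibly disconnected, and a cycle $\Gamma_k\in\CH^{k+1}(Y_k\times S^k)_{\QQ}$ such that
\begin{equation*}
\textstyle\bigwedge^k H\subset \Gamma_{k*}H^2(Y_k).
\end{equation*}
In particular $\bigwedge^k H$ is supported in codimension $k-1$, and its Hodge classes are algebraic.
\end{thm}

Exterior powers turn out to control all Hodge tensors, including the symmetric ones given by real multiplication.

\begin{thm}\label{thm:second}
For every $m\ge1$, every Hodge class in $T^{\otimes m}\subset H^{2m}(S^m)$ is algebraic. In particular every Hodge endomorphism of $T$ is induced by an algebraic cycle on $S\times S$.
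\end{thm}

\begin{crl}\label{crl:powers}
\begin{enumerate}
\item If $T\not\cong T(A)$, the Hodge conjecture holds for $S\times S$.
\item If $\End(A)=\ZZ$ and $T\not\cong T(A)$, it holds for all powers of $S$.
\item If $\dim T\ge 6$ and $A$ has no non-zero abelian subvariety of CM type, it holds for all powers of $S$.
\end{enumerate}
\end{crl}

Schoen~\cite{Sch} proved that the Weil classes attached to a cyclic \'etale cover of a curve are algebraic. Our last result is an analogue in dimension two. If a cyclic group of order $m$ acts on a variety, we denote by $H^i_{\rm prim}$ the part of its cohomology on which a generator has primitive $m$-th roots of unity as eigenvalues.

\begin{thm}\label{thm:third}
Let $X$ be a smooth projective surface of maximal Albanese dimension with $\chi(\cO_X)=1$, and let $e$ be its topological Euler characteristic. Let $X'\to X$ be a connected cyclic \'etale cover of degree $m\ge 2$ such that $H^1_{\rm prim}(X')=0$. Then $H^2_{\rm prim}(X')$ has dimension $e$ over $\QQ(\zeta_m)$, and
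\begin{equation*}
\textstyle\bigwedge^e_{\QQ(\zeta_m)}H^2_{\rm prim}(X')\subset H^{2e}\bigl((X')^e\bigr)
\end{equation*}
consists of algebraic classes.
\end{thm}

The three theorems have a common source.

\begin{kob}
Push $\bigwedge^k H$ forward to $A$ by the sum map $S^k\to A$. Positivity on the abelian variety bounds the Hodge types of the resulting sheaves by those of their global cohomology. The bound leaves only Tate skyscrapers, weight one variations on curves, and finite local systems on surfaces. Each of these comes from a surface. The correspondence between two consecutive surfaces is supported on a fourfold, where it is a divisor class.
\end{kob}

Using the sum map to study a top exterior power is Schoen's idea, in the case of curves. Convolution of perverse sheaves on abelian varieties was developed by Kr\"amer and Weissauer~\cite{KW}, and Lawrence and Sawin~\cite{LS} combined it with Hodge numbers. The positivity that we need is due to Pareschi, Popa and Schnell~\cite{PPS}. Reading morphisms of direct images as correspondences follows Chriss--Ginzburg~\cite{CG} and Corti--Hanamura~\cite{CH}.

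\begin{rmk}
These results fall short of the two central problems around~\cite{OG}. We construct no Kuga--Satake cycle, and we prove nothing about Weil classes on general abelian varieties of Weil type. We also do not treat Hodge classes that link $T$ with $H^1(A)$. The hypotheses of Corollary~\ref{crl:powers} are there to exclude them.
\end{rmk}

\subsection{Organization of the paper}
Section~\ref{sec:modules} contains the facts on Hodge modules that make up the key observation. In Section~\ref{sec:wedge} we prove a general statement on exterior powers, Theorem~\ref{thm:general}, and we deduce Theorems~\ref{thm:first} and~\ref{thm:third}. In Section~\ref{sec:powers} we prove Theorem~\ref{thm:second} and Corollary~\ref{crl:powers}, and we give an example.

\subsection{Conventions}
Varieties are complex. Cohomology has rational coefficients unless a complex local system is displayed. A class is \emph{algebraic} if it is a rational combination of classes of subvarieties.

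We let $D(A)$ be the bounded derived category of mixed Hodge modules on $A$, and we let $\cH^j$ be its cohomology functors. Direct images are derived. The term \emph{Hodge module}, with no adjective, means polarizable pure Hodge module with rational coefficients.

\section{Hodge modules on an abelian variety}\label{sec:modules}
\subsection{Set up}
In this section and in the next one, $A$ is an abelian variety of dimension at least $2$. We use the following results of Saito~\cite{Sa1,Sa2}. For the unitary twist in~(S3) see also~\cite{PPS}.
\begin{enumerate}
\item[(S1)] If $Y$ is smooth and projective of dimension $d$ and $f\colon Y\to A$ is a morphism, then $f_{*}\QQ_Y[d]$ is pure of weight $d$. A pure complex $M$ is isomorphic to $\bigoplus_j\cH^j(M)[-j]$, and the category of Hodge modules is semisimple.
\item[(S2)] A simple Hodge module of weight $w$ has the form $Q=\IC_Z(V)$. Here $Z\subset A$ is irreducible, say of dimension $s$, and $V$ is a simple polarizable variation of Hodge structure of weight $w-s$ on a smooth dense open subset of $Z$. Hard Lefschetz holds: $H^{-i}(A,Q)\cong H^i(A,Q)(i)$.
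\item[(S3)] For such a $Q$, let $p$ be the largest integer with $F^pV\neq0$. Let $\cS(Q)$ be the first non-zero step of the Hodge filtration of $Q$; it is a coherent sheaf. If $\lambda$ is a unitary local system of rank one, with associated line bundle $L$, then
\begin{equation*}
H^i(A,\cS(Q)\otimes L)=F^{p+s}H^i(A,Q\otimes\lambda).
\end{equation*}
\end{enumerate}
The \emph{convolution} of $M,M'\in D(A)$ is $M*M':=\mu_{*}(M\boxtimes M')$, where $\mu$ is the group law. Its cohomology is $H^{*}(A,M)\otimes H^{*}(A,M')$.

\subsection{Concentrated complexes}
\begin{dfn}
A pure complex $M\in D(A)$ is \emph{concentrated} if $H^i(A,M)=0$ for $i\neq0$. If so, we let $M^{\flat}$ be the sum of those simple submodules of $\cH^0(M)$ that have non-zero cohomology.
\end{dfn}

\begin{lmm}\label{lmm:flat}
Let $M$ be concentrated.
\begin{enumerate}
\item $M^{\flat}$ is a direct summand of $M$, and $H^0(A,M)=H^0(A,M^{\flat})$, functorially in $M$.
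\item Let $Q,Q'\subset M^{\flat}$ be submodules. If $H^0(A,Q)\subset H^0(A,Q')$, then $Q\subset Q'$.
\end{enumerate}
\end{lmm}
\begin{proof}
By (S1), the cohomology of $\cH^j(M)$ lives in degree $-j$. Hard Lefschetz forces it to vanish if $j\neq0$. Item~(1) now follows from the perverse spectral sequence and (S1).

For Item~(2), consider the image of $Q$ in $M^{\flat}/Q'$. By semisimplicity its cohomology is the image of $H^0(A,Q)$, which is zero. Every simple constituent of $M^\flat$ has non-zero cohomology, so the image is zero.
\end{proof}

\subsection{The extreme Hodge type is attained}
\begin{prp}\label{prp:extreme}
Let $Q=\IC_Z(V)$ be a simple concentrated Hodge module with $H^0(A,Q)\neq0$. Let $s$ and $p$ be as in {\rm (S2)} and {\rm (S3)}. Then
\begin{equation*}
F^{p+s}H^0(A,Q)\neq0.
\end{equation*}
\end{prp}
\begin{proof}
Let $Q_{\CC}$ be the complex perverse sheaf underlying $Q$. The isotypic components of the rational local system underlying $V$ are subvariations of Hodge structure~\cite[4.2.8]{D2}, so there is only one of them. Hence the simple constituents of $Q_{\CC}$ are conjugate under automorphisms of $\CC$, and they all have the same Euler characteristic. It is positive, because $Q$ is concentrated and $H^0(A,Q)\ne0$. Twisting by a local system of rank one does not change Euler characteristics. Thus
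\begin{equation}\label{eq:positive}
\text{every non-zero quotient of a twist of $Q_{\CC}$ has positive Euler characteristic.}
\end{equation}

By~\cite[Theorem D]{PPS}, each graded piece of the Hodge filtration of a Hodge module on $A$ is a finite direct sum of sheaves $\pi^{*}\cF\otimes L^{-1}$. Here $\pi\colon A\to B$ is a surjective homomorphism with connected fibres, $\cF$ is an M-regular sheaf on $B$, and $L\in\Pic^0(A)$. Choose a non-zero summand of $\cS(Q)$ of this form. An M-regular sheaf is continuously globally generated~\cite{PP}, so by semicontinuity
\begin{equation}\label{eq:sections}
H^0(B,\cF\otimes\alpha)\neq0\qquad\text{for all }\alpha\in\Pic^0(B).
\end{equation}
Let $r:=\dim\ker\pi$. If $r=0$, then $H^0(A,\cS(Q))\neq0$ by~\eqref{eq:sections}, and the proposition follows from (S3).

Suppose that $r>0$. The complex $\pi_{*}\cO_A$ is a sum of shifted trivial bundles, one of which is $\cO_B[-r]$. Hence~\eqref{eq:sections} gives
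\begin{equation*}
H^r(A,\cS(Q)\otimes L\otimes\pi^{*}\alpha)\neq0\qquad\text{for all }\alpha\in\Pic^0(B).
\end{equation*}
Let $\lambda$ be the unitary local system corresponding to $L$, and let $N:=\pi_{*}(Q_{\CC}\otimes\lambda)$. By (S3) we have $H^r(B,N\otimes\nu)\neq0$ for every unitary character $\nu$ of $\pi_1(B)$.

These characters are Zariski dense in the group of all characters. A perverse sheaf on $B$, twisted by a general character, has cohomology only in degree $0$; see~\cite{KW,Sn}. So for general $\nu$ we get
\begin{equation*}
H^r(B,N\otimes\nu)=H^0(B,{}^p\cH^r(N)\otimes\nu),
\end{equation*}
and therefore ${}^p\cH^r(N)\neq0$. Since $\pi$ is smooth and proper with connected fibres of dimension $r$, the perverse sheaf $\pi^{*}\,{}^p\cH^r(N)[r]$ is a quotient of $Q_{\CC}\otimes\lambda$, by~\cite[4.2.6]{BBD}. Its Euler characteristic is zero, because the fibres of $\pi$ are tori of positive dimension. This contradicts~\eqref{eq:positive}.
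\end{proof}

\subsection{Modules that come from surfaces}
\begin{dfn}
A Hodge module $Q$ of weight $2k$ is \emph{of surface type} if it is a direct summand of $f_{*}\QQ_Y[2](1-k)$, where $Y$ is smooth and projective of pure dimension $2$, and $f\colon Y\to A$ is non-constant on every component.
\end{dfn}
Taking disjoint unions, we see that a finite direct sum of modules of surface type is of surface type.

\begin{lmm}\label{lmm:surface}
Let $Q=\IC_Z(V)$ be simple of weight $2k$, and assume that the monodromy of $V$ preserves a lattice. Then $Q$ is of surface type in each of the following cases:
\begin{enumerate}
\item $\dim Z=2$, and $V$ has type $(k-1,k-1)$.
\item $\dim Z=1$, and $V$ has types $(k,k-1)$ and $(k-1,k)$.
\item $\dim Z=0$, and $V$ has type $(k,k)$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) The monodromy preserves a lattice and a definite form, so it is finite. Let $Y$ be a smooth projective model of a Galois cover that trivializes $V$, chosen so that the map $f\colon Y\to Z\subset A$ is a morphism. Over a dense open subset of $Z$, the variation $V(k-1)$ is a summand of $f_{*}\QQ_Y$. By (S1) and (S2), $Q(k-1)$ is a summand of $f_{*}\QQ_Y[2]$.

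(2) The variation $V(k-1)$ is the first cohomology of an abelian scheme over an open subset of $Z$; see~\cite[4.4.3]{D2}. In its generic fibre take a smooth curve cut out by very ample divisors. Spread the curve out, and let $f\colon Y\to Z\subset A$ be a smooth projective model of the total space. By weak Lefschetz and semisimplicity, $V(k-1)$ is generically a summand of $R^1f_{*}\QQ_Y$. We conclude as in~(1).

(3) Here $Q=\QQ_x(-k)$ for a point $x\in A$. Choose a smooth projective surface $Y_0\subset A$ through $x$, and let $f\colon Y\to Y_0\subset A$ be its blow-up at $x$. Then $f_{*}\QQ_Y[2]=\QQ_{Y_0}[2]\oplus\QQ_x(-1)$.
\end{proof}

\subsection{From morphisms to cycles}
\begin{lmm}\label{lmm:cycle}
Let $Y$ and $W$ be smooth and projective, of pure dimensions $2$ and $4$. Let $f\colon Y\to A$ and $g\colon W\to A$ be morphisms such that $\dim(Y\times_A W)\le4$. Let
\begin{equation*}
\varphi\colon f_{*}\QQ_Y[2](-1)\longrightarrow g_{*}\QQ_W[4]
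\end{equation*}
be a morphism in $D(A)$. Then the map $H^{*}(Y)(-1)\to H^{*+2}(W)$ defined by $\varphi$ is induced by an algebraic cycle of dimension $3$ on $Y\times W$.
\end{lmm}
\begin{proof}
Let $Z:=Y\times_A W$. In the derived category of constructible sheaves, Verdier duality and proper base change give an isomorphism
\begin{equation*}
\Hom(f_{*}\QQ_Y[2],g_{*}\QQ_W[4])\cong H_6(Z).
\end{equation*}
Under this isomorphism a morphism acts on cohomology as the correspondence defined by the image of its class in $H_6(Y\times W)$; see~\cite[\S8.6]{CG} and~\cite{CH}. Let $\gamma\in H_6(Y\times W)$ be the class attached to $\varphi$. Since $\varphi$ is a morphism in $D(A)$, every K\"unneth component of $\gamma$ acts as a morphism of Hodge structures. Hence $\gamma$ is a Hodge class.

Let $\widetilde Z$ be the disjoint union of resolutions of the irreducible components of $Z$. By~\cite[8.2.8]{D3}, the groups $H_6(\widetilde Z)$ and $H_6(Z)$ have the same image in $H_6(Y\times W)$. Polarizable Hodge structures are semisimple, so $\gamma$ is the image of a Hodge class in $H_6(\widetilde Z)$. On a component of dimension $4$ this class is algebraic by the Lefschetz $(1,1)$ theorem. On a component of dimension $3$ it is a multiple of the fundamental class. On the remaining components it is zero.
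\end{proof}

\section{Exterior powers}\label{sec:wedge}
\subsection{Set up}
Let $S$ be any connected smooth projective surface, and let $a\colon S\to A$ be generically finite onto its image. Let $P$ be a concentrated direct summand of $a_{*}\QQ_S[2]$, equipped with an action of a number field $K$. Set
\begin{equation*}
H:=H^0(A,P)\subset H^2(S),\qquad H_{\CC}=\bigoplus_{\sigma\colon K\to\CC}H_{\sigma}.
\end{equation*}
We let $\bigwedge^k_K H$ be the rational subspace of $H^{\otimes k}\subset H^{2k}(S^k)$ whose complexification is $\bigoplus_{\sigma}\bigwedge^kH_{\sigma}$. It is the image of the product of two commuting projectors. One is antisymmetrization, and the other is the idempotent of $K^{\otimes k}$ belonging to the multiplication map $K^{\otimes k}\to K$.

\begin{thm}\label{thm:general}
Assume that $\dim H^{2,0}_{\sigma}\le1$ for all $\sigma$. Then for every $k\ge1$ there exist a smooth projective $Y_k$ of pure dimension $2$, a morphism of Hodge structures
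\begin{equation*}
\textstyle\iota_k\colon\bigwedge^k_KH\longrightarrow H^2(Y_k)(1-k),
\end{equation*}
and a cycle $\Gamma_k\in\CH^{k+1}(Y_k\times S^k)_{\QQ}$, such that $\Gamma_{k*}\circ\iota_k$ is the inclusion of $\bigwedge^k_KH$ in $H^{2k}(S^k)$. In particular the Hodge classes in $\bigwedge^k_KH$ are algebraic.
\end{thm}

The last sentence follows from the rest by the Lefschetz $(1,1)$ theorem on $Y_k$. The proof of the rest occupies the next two subsections. By Lemma~\ref{lmm:flat} we may replace $P$ by $P^{\flat}$, and we do so.

Complex conjugation gives $\dim H^{0,2}_{\sigma}\le1$ for all $\sigma$. Hence $\bigwedge^k_KH$ has only the types $(k+1,k-1)$, $(k,k)$ and $(k-1,k+1)$. In particular
\begin{equation}\label{eq:level}
\textstyle F^{k+2}\bigwedge^k_KH=0.
\end{equation}
We also need a dimension count.

\begin{lmm}\label{lmm:dimension}
Let $R$ be an irreducible variety, and let $h\colon R\to A$ be a non-constant morphism. Then $\dim(R\times_AS)\le\dim R$.
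\end{lmm}
\begin{proof}
The map $a$ has finite fibres outside a finite set $\Sigma\subset A$, and its fibres over $\Sigma$ have dimension $1$. So $R\times_AS\to R$ has finite fibres outside $h^{-1}(\Sigma)$, and fibres of dimension $1$ over it. The set $h^{-1}(\Sigma)$ is a proper closed subset of $R$.
\end{proof}

\subsection{Exterior powers as Hodge modules}
Let $a_k\colon S^k\to A$ be the map $(x_1,\dots,x_k)\mapsto\sum_i a(x_i)$. The convolution power $P^{*k}$ is a direct summand of $a_{k*}\QQ_{S^k}[2k]$. It is pure of weight $2k$ and concentrated, and its cohomology is $H^{\otimes k}$.

A permutation of the factors of $S^k$ commutes with $a_k$, so it acts on $a_{k*}\QQ_{S^k}[2k]$. Composing with the inclusion and the projection, we get an endomorphism of $P^{*k}$ that induces the given permutation of $H^{\otimes k}$. The algebra $K^{\otimes k}$ acts on $P^{*k}$ as well. Hence some endomorphism of $P^{*k}$ induces the projector of $H^{\otimes k}$ onto $\bigwedge^k_KH$. Let
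\begin{equation*}
Q_k\subset(P^{*k})^{\flat}
\end{equation*}
be the image of the induced endomorphism of $(P^{*k})^{\flat}$. Then $Q_k$ is a Hodge module of weight $2k$, it is a direct summand of $P^{*k}$, and
\begin{equation}\label{eq:cohomology}
\textstyle H^0(A,Q_k)=\bigwedge^k_KH.
\end{equation}
Note that $Q_1=P$.

\begin{lmm}\label{lmm:step}
For $k\ge2$ there is a split monomorphism $j_k\colon Q_k\to Q_{k-1}*P$ in $D(A)$ that induces the inclusion $\bigwedge^k_KH\subset\bigl(\bigwedge^{k-1}_KH\bigr)\otimes H$.
\end{lmm}
\begin{proof}
The complex $Q_{k-1}*P$ is a direct summand of $P^{*k}$, with cohomology $\bigl(\bigwedge^{k-1}_KH\bigr)\otimes H$. By~\eqref{eq:cohomology} and Item~(2) of Lemma~\ref{lmm:flat}, we have $Q_k\subset(Q_{k-1}*P)^{\flat}$. The lemma follows from semisimplicity and Item~(1) of the same lemma.
\end{proof}

\begin{prp}\label{prp:surface}
Every $Q_k$ is of surface type.
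\end{prp}
\begin{proof}
We use induction on $k$. For $k=1$ take the map $a$ itself. Let $k\ge2$, and suppose that $Q_{k-1}$ is a summand of $f_{*}\QQ_Y[2](2-k)$, with $f$ non-constant on every component of $Y$. Let $W:=Y\times S$, and define $g\colon W\to A$ by $g(y,x):=f(y)+a(x)$. By Lemma~\ref{lmm:step},
\begin{equation}\label{eq:summand}
\text{$Q_k$ is a direct summand of $g_{*}\QQ_W[4](2-k)$.}
\end{equation}

Let $Q=\IC_Z(V)$ be a simple summand of $Q_k$, and let $s$ and $p$ be as in (S2) and (S3). By~\eqref{eq:summand}, the local system $V$ is a summand of the restriction of $R^{4-s}g_{*}\QQ_W$ to an open subset of $Z$. So its monodromy preserves a lattice.

The module $Q$ is concentrated and has non-zero cohomology. Proposition~\ref{prp:extreme}, together with~\eqref{eq:level} and~\eqref{eq:cohomology}, gives
\begin{equation*}
p+s\le k+1.
\end{equation*}
On the other hand $V$ has weight $2k-s$, so $2p\ge 2k-s$ by Hodge symmetry. It follows that $s\le2$. If $s=2$, then $p=k-1$, and $V$ has type $(k-1,k-1)$. If $s=1$, then $p=k$, and $V$ has types $(k,k-1)$ and $(k-1,k)$.

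If $s=0$, say $Z=\{z\}$, the inequality is not enough, and we use~\eqref{eq:summand} again. Taking stalks at $z$, we see that $V$ is a direct summand of the mixed Hodge structure $H^4(g^{-1}(z))(2-k)$. Lemma~\ref{lmm:dimension}, applied to the map $y\mapsto z-f(y)$, shows that $\dim g^{-1}(z)\le2$. Hence $H^4(g^{-1}(z))$ is a sum of copies of $\QQ(-2)$, and $V$ has type $(k,k)$.

In all three cases Lemma~\ref{lmm:surface} applies.
\end{proof}

\subsection{Construction of the cycles}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prp:surface} we may choose, for every $k$, a map $f_k\colon Y_k\to A$ that is non-constant on every component, and morphisms
\begin{equation*}
Q_k\overset{i_k}{\longrightarrow}f_{k*}\QQ_{Y_k}[2](1-k)\overset{r_k}{\longrightarrow}Q_k,\qquad r_k\circ i_k=\mathrm{id}.
\end{equation*}
For $k=1$ we take $Y_1=S$, $f_1=a$, and the given inclusion of $P$. Let $\iota_k$ be the map induced by $i_k$ on cohomology.

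We construct $\Gamma_k$ by induction, starting with the diagonal for $k=1$. Let $k\ge2$. Let $W:=Y_{k-1}\times S$, and let $g(y,x):=f_{k-1}(y)+a(x)$. Consider
\begin{equation*}
\varphi:=(i_{k-1}*i_1)\circ j_k\circ r_k\colon\ f_{k*}\QQ_{Y_k}[2](1-k)\longrightarrow g_{*}\QQ_W[4](2-k).
\end{equation*}
We have
\begin{equation*}
Y_k\times_AW=(Y_k\times Y_{k-1})\times_AS,
\end{equation*}
where $Y_k\times Y_{k-1}$ maps to $A$ by $(y',y)\mapsto f_k(y')-f_{k-1}(y)$. This map is non-constant on every component. By Lemma~\ref{lmm:dimension}, the fibre product has dimension at most $4$.

Apply Lemma~\ref{lmm:cycle} to the Tate twist $\varphi(k-2)$. It gives an algebraic cycle $\Phi$ on $Y_k\times W$ that acts on cohomology as $\varphi$ does. By Lemma~\ref{lmm:step}, for $u\in\bigwedge^k_KH$ we have
\begin{equation*}
\Phi_{*}\iota_k(u)=(\iota_{k-1}\otimes\iota_1)(u)\in H^2(Y_{k-1})\otimes H^2(S).
\end{equation*}
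Set $\Gamma_k:=(\Gamma_{k-1}\times\Delta_S)\circ\Phi$. The inductive hypothesis gives $\Gamma_{k*}\iota_k(u)=u$.
\end{proof}

\subsection{Proof of the first main result}
Let $a\colon S\to A$ be as in Theorem~\ref{thm:first}. The trace map splits
\begin{equation*}
a_{*}\QQ_S[2]=\QQ_A[2]\oplus P,
\end{equation*}
and $H^i(A,P)$ is the kernel of the surjection $a_{*}\colon H^{i+2}(S)\to H^{i+2}(A)$. Since $q=2$, the surfaces $S$ and $A$ have the same Betti numbers outside degree $2$. Hence $P$ is concentrated, and $H^0(A,P)=H$. Since $p_g=2$, we have $h^{2,0}(H)=1$.

Now apply Theorem~\ref{thm:general} with $K=\QQ$. The cycle $\Gamma_k$ has dimension $k+1$, so the projection of its support to $S^k$ has codimension at least $k-1$. This proves Theorem~\ref{thm:first}.\qed

\subsection{Proof of the third main result}
Let $A$ be the Albanese variety of $X$, and let $a\colon X'\to A$ be the composite map. Let $P$ be the summand of $a_{*}\QQ_{X'}[2]$ on which the covering group acts through $K:=\QQ(\zeta_m)$. Then $H^i(A,P)=H^{i+2}_{\rm prim}(X')$.

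The groups $H^0_{\rm prim}$ and $H^4_{\rm prim}$ vanish, because $X'$ is connected and $m\ge2$. The group $H^1_{\rm prim}$ vanishes by hypothesis, and $H^3_{\rm prim}$ vanishes by Poincar\'e duality. So $P$ is concentrated.

Each $H_{\sigma}$ equals $H^2(X,\lambda)$ for a local system $\lambda$ of rank one and order $m$, whose other cohomology groups vanish. Let $L$ be the associated line bundle. By the Hodge decomposition,
\begin{equation*}
\dim H_{\sigma}=e,\qquad\dim H^{2,0}_{\sigma}=\chi(\omega_X\otimes L)=1,\qquad\dim H^{0,2}_{\sigma}=\chi(L)=1.
\end{equation*}
Thus Theorem~\ref{thm:general} applies. Every line $\bigwedge^eH_{\sigma}$ has type $(e,e)$, so $\bigwedge^e_KH$ consists of Hodge classes. They are algebraic, and Theorem~\ref{thm:third} is proved.\qed

\section{Hodge classes on powers}\label{sec:powers}
We return to the notation of Theorem~\ref{thm:second}. We denote Hodge groups by $\Hg$.

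\subsection{Proof of the second main result}
The intersection form is non-degenerate on $T$, and we use it to identify $T\otimes T$ with $\End_{\QQ}(T)$. Call an element of $T_{\CC}^{\otimes m}$ \emph{good} if it is a complex linear combination of algebraic classes on $S^m$. A rational class that is good is algebraic. It therefore suffices to prove that all tensors invariant under $\Hg(T)_{\CC}$ are good.

Good tensors are closed under tensor products and under permutation of the factors. They are also closed under contraction of two factors by the intersection form, because this operation is restriction to a partial diagonal followed by a push-forward. By Theorem~\ref{thm:first},
\begin{equation}\label{eq:good}
\textstyle\text{every element of $\bigwedge^kT_{\CC}$ invariant under $\Hg(T)_{\CC}$ is good.}
\end{equation}

Let $E$ be the algebra of Hodge endomorphisms of $T$. By Zarhin~\cite{Za}, $E$ is a totally real field or a CM field, and adjunction for the intersection form acts on it as complex conjugation. Moreover $\Hg(T)$ is the identity component of the centralizer of $E$ in $\mathrm O(T)$. Write $T_{\CC}=\bigoplus_{\sigma\colon E\to\CC}T_{\sigma}$, and let $n:=\dim_ET$.

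\medskip
\noindent\emph{Suppose that $E$ is totally real.}
The spaces $T_{\sigma}$ are mutually orthogonal, and $\Hg(T)_{\CC}=\prod_{\sigma}\mathrm{SO}(T_{\sigma})$. Choose an orthonormal basis $v_1,\dots,v_n$ of $T_{\sigma}$, and let
\begin{equation*}
d_{\sigma}:=\sum_{\tau\in\mathfrak S_n}\mathrm{sgn}(\tau)\,v_{\tau(1)}\otimes\dots\otimes v_{\tau(n)},\qquad
b_{\sigma}:=\sum_{i=1}^nv_i\otimes v_i.
\end{equation*}
By the first fundamental theorem of invariant theory, the invariant tensors are spanned by permutations of products of the $d_{\sigma}$ and the $b_{\sigma}$.

The tensor $d_{\sigma}$ is good by~\eqref{eq:good}. In $d_{\sigma}\otimes d_{\sigma}$, contract the $i$-th factor of the first copy with the $i$-th factor of the second, for $i=1,\dots,n-1$. The result is $(n-1)!\,b_{\sigma}$. Hence $b_{\sigma}$ is good as well.

\medskip
\noindent\emph{Suppose that $E$ is a CM field.}
Now $T_{\bar\sigma}$ is dual to $T_{\sigma}$, and $\Hg(T)_{\CC}$ is the product of the groups $\mathrm{GL}(T_{\sigma})$, one for each pair $\{\sigma,\bar\sigma\}$. By the first fundamental theorem, the invariant tensors are spanned by permutations of products of elements of $E\otimes\CC\subset T_{\CC}^{\otimes2}$.

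Choose a generator $\alpha$ of $E$ over $\QQ$ with $\bar\alpha=-\alpha$. Then $\alpha$ is a Hodge class in $\bigwedge^2T$, so it is good by~\eqref{eq:good}. Its positive powers are obtained from tensor powers by contraction, so they are good. They span $E$, because $\alpha$ is invertible.

This proves Theorem~\ref{thm:second}.\qed

\subsection{The Hodge conjecture for powers}
\begin{proof}[Proof of Corollary~\ref{crl:powers}]
There is a decomposition of Hodge structures
\begin{equation*}
H^{*}(S)=a^{*}H^{*}(A)\oplus N\oplus T,
\end{equation*}
where $N$ is spanned by divisor classes. Up to permuting the factors, $H^{*}(S^m)$ is a direct sum of the Hodge structures $H^{*}(A^i)\otimes N^{\otimes j}\otimes T^{\otimes l}$ with $i+j+l=m$. It suffices to treat Hodge classes in $H^{*}(A^i)\otimes T^{\otimes l}$.

The Hodge conjecture holds for all powers of an abelian surface~\cite{MZ}. This settles the case $l=0$, and Theorem~\ref{thm:second} settles the case $i=0$. If $i=l=1$, a non-zero Hodge class gives an isomorphism $T\cong T(A)$. This proves Item~(1).

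For Items~(2) and~(3) we show that
\begin{equation}\label{eq:product}
\Hg(H^1(A)\oplus T)=\Hg(A)\times\Hg(T).
\end{equation}
Granting this, every Hodge class in $H^{*}(A^i)\otimes T^{\otimes l}$ is a sum of products of Hodge classes of the two factors, and so it is algebraic.

In both cases $A$ has no non-zero abelian subvariety of CM type. By the list in~\cite{MZ}, the Lie algebra of $\Hg(A)$ is then semisimple, and each of its $\QQ$-simple factors has real form $\mathfrak{sl}_2(\mathbb R)$, $\mathfrak{sl}_2(\mathbb R)^2$ or $\mathfrak{sp}_4(\mathbb R)$. Suppose that~\eqref{eq:product} fails. By Goursat's lemma, one of these factors, say $\mathfrak s$, is also a factor of the Lie algebra $\mathfrak h$ of $\Hg(T)$.

Let $E_0$ be the maximal totally real subfield of $E$. Then $\mathfrak h$ is a Lie algebra over $E_0$, and so is each of its simple factors. Because $h^{2,0}(T)=1$, it is compact at all real places of $E_0$ but one. The real form of $\mathfrak s$ has no compact factor, so $E_0=\QQ$. Thus $\mathfrak h_{\CC}$ is $\mathfrak{so}_n$ with $n=\dim T$, or $\mathfrak{gl}_n$ with $2n=\dim T$. It has a factor $\mathfrak{sl}_2$ or $\mathfrak{sp}_4$, which forces $\dim T\le5$. This proves Item~(3).

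If $\End(A)=\ZZ$, then $\mathfrak s=\mathfrak{sp}_4$. Hence $\dim T=5$ and $\mathfrak h=\mathfrak s$, and the Lie algebra of the left hand side of~\eqref{eq:product} is isomorphic to $\mathfrak s$. Both $T$ and $T(A)$ are absolutely irreducible representations of it of dimension $5$, and there is only one such representation. So $T\cong T(A)$ as Hodge structures. This proves Item~(2).
\end{proof}

\subsection{An example}
Let $(A,\Theta)$ be a principally polarized abelian surface, and let $a\colon S\to A$ be a double cover branched along a smooth curve in $|2\Theta|$, with $a_{*}\cO_S=\cO_A\oplus\cO_A(-\Theta)$. Then $p_g=q=2$, so Theorems~\ref{thm:first} and~\ref{thm:second} apply. The branch curve has genus $5$, and therefore $e=8$.

For every non-trivial $\alpha\in\Pic^0(A)$ we have
\begin{equation*}
H^1(S,a^{*}\alpha)=H^1(A,\alpha)\oplus H^1(A,\alpha(-\Theta))=0.
\end{equation*}
By Hodge symmetry, the hypothesis of Theorem~\ref{thm:third} holds for the cover $S'\to S$ defined by any character of $\pi_1(A)$ of finite order $m\ge2$. We obtain, for every $m\ge2$, a space of algebraic Weil classes
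\begin{equation*}
\textstyle\bigwedge^8_{\QQ(\zeta_m)}H^2_{\rm prim}(S')\subset H^{16}\bigl((S')^8\bigr)
\end{equation*}
of dimension $[\QQ(\zeta_m):\QQ]$.

\end{document}
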